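\documentclass{amsart}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}

\begin{document}

\title{The limits of tomographic control for the Fourier extension operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Mizohata--Takeuchi conjecture cannot be repaired by
replacing lines with any other polynomially large family of curves. In
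every dimension, given any $R^M$ measures of linear growth, there is a
weight on $B_R$ whose weighted extension constant for the sphere exceeds
its integral against each of them by a factor $R^{c/\log M}$. We also
determine asymptotically the critical exponent $q_n$ in the Sobolev
variants of the conjecture proposed by Bennett and Nakamura, proving that
$q_n=\frac n2+n^{\frac12+o(1)}$. The counterexamples come from random
solutions of the Schr\"odinger equation over residue rings of number
fields. The positive results combine planar X-ray inversion with a
broad--narrow analysis.
\end{abstract}

\maketitle

\section{Introduction and statements of results}

This paper asks how much of the weighted $L^2$ theory of the Fourier
extension operator is visible to tomography. After recalling the
background we state our results, which fall into two groups. The first
(Section 1.2) concerns integrals of the weight over arbitrary families of
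curves. The second (Section 1.3) concerns Sobolev norms of its X-ray
transform, and addresses a problem raised by Bennett and Nakamura in
\cite{BN}, which is our starting point.

\subsection{Background: weighted extension inequalities}
For $n\ge2$ and $g\in L^2(\Sp)$ let
$$
Eg(x)=\widehat{gd\sigma}(x)=\int_{\Sp}e^{ix\cdot\xi}g(\xi)\,d\sigma(\xi),
$$
and let $Xw(\omega,v)=\int_\R w(v+s\omega)\,ds$ be the X-ray transform,
where $\omega\in\Sp$ and $v\in\langle\omega\rangle^\perp$. The local form
of the \emph{Mizohata--Takeuchi conjecture} predicted that
\begin{equation}\label{MT}
\int_{B_R}|Eg|^2w\lesssim_\varepsilon R^\varepsilon\|Xw\|_\infty\|g\|_2^2
\end{equation}
for all weights $w\ge0$. This is true for radial weights \cite{BRV}, and
Carbery, Iliopoulou and Wang \cite{CIW} proved it in general with an
additional factor $R^{\frac{n-1}{n+1}}$. Cairo \cite{Ca} showed that some
growth in $R$ is necessary. Very recently Cairo, Fenves, Kova\v c,
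Oliveira, Zakharov and Zhang \cite{CFKOZZ} showed that \eqref{MT}, and with
it the stronger conjecture of Stein, fails by a small power of $R$.

There are two natural responses. One may integrate $w$ over a richer
family of objects than lines, or one may keep the lines and measure $Xw$
in a stronger norm. We consider these in turn.

\subsection{Tomography with arbitrary curves}
We say that a positive measure $\mu$ on $\R^n$ has \emph{linear growth} if
$\mu(B(x,r))\le r$ for all $x\in\R^n$ and $r\ge1$. Up to constant factors,
examples include arclength on a line or on an algebraic curve of bounded
degree, and averages of such measures. By the Agmon--H\"ormander
inequality \cite{AH},
\begin{equation}\label{AH}
\int_{B(x,r)}|Eg|^2\lesssim r\|g\|_2^2,
\end{equation}
the measures $|Eg|^2dx$ with $\|g\|_2=1$ are further examples. Hence
\eqref{MT} becomes trivially true if lines are replaced by \emph{all}
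measures of linear growth. A useful substitute for \eqref{MT} should
select a small subfamily, such as one described by finitely many
parameters. At unit resolution in $B_R$ such a family has $R^{O(1)}$
members. Our first theorem rules out every choice of this size.

\begin{theorem}\label{t:tests}
There is an absolute constant $c_0>0$ with the following property. Let
$n\ge2$, $R\ge n$ and $M\ge2$, and let $\mathcal M$ be any family of at
most $R^M$ measures of linear growth on $\R^n$. Then there are $g\neq0$
and a set $Y\subset B_R$, which is a finite union of axis-parallel boxes
with sides of length at least $1$, such that
$$
\int_Y|Eg|^2\gtrsim_n R^{c_0/\log M}
\Big(1+\max_{\mu\in\mathcal M}\mu(Y)\Big)\|g\|_2^2 .
$$
\end{theorem}

The family $\mathcal M$ needs no structure, and $M$ may depend on $R$. In
particular, an inequality with no loss at all requires at least
$\exp(R^c)$ measures for some $c>0$. We record two special cases.

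\begin{corollary}\label{c:tests}
Let $n\ge2$ and $M\ge 2$. There is $c>0$ such that the following hold for
all sufficiently large $R$.
\begin{enumerate}
\item There are $Y\subset B_R$ of positive measure and a unit vector
$g\in L^2(\Sp)$ with $\int_Y|Eg|^2\ge R^c\,\mathrm{length}(\gamma\cap Y)$
for every semialgebraic curve $\gamma$ of complexity at most $M$.
\item Given at most $R^M$ unit vectors $g_j\in L^2(\Sp)$, there are
$Y\subset B_R$ of positive measure and a unit vector $g$ with
$\int_Y|Eg|^2\ge R^c\max_j\int_Y|Eg_j|^2$.
\end{enumerate}
\end{corollary}

For lines, Part (1) is the spherical case of the theorem of
\cite{CFKOZZ}. Part (2) shows that the weighted inequality has no testing
characterisation of Carleson type, even up to a factor $R^\varepsilon$. It
applies to wave packets, Gaussian beams, reproducing kernels, and any
other polynomially large dictionary.

\subsection{Sobolev norms of the X-ray transform}
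For $1\le q\le\infty$ let
$$
\mathcal N_q(w)=\big\|(-\Delta_v)^{\frac{n-1}{2q}}Xw\big\|_{L^\infty_\omega L^q_v}.
$$
Bennett and Nakamura \cite{BN} placed \eqref{MT} at the end $q=\infty$ of
the family of inequalities
\begin{equation}\label{SMT}
\int_{B_R}|Eg|^2w\lesssim_\varepsilon R^\varepsilon\,\mathcal N_q(w)\|g\|_2^2,
\end{equation}
and raised the problem of making $q$ as large as possible. They proved
\eqref{SMT} for $n=2$ and $q\le2$. Bennett, Guti\'errez, Nakamura and
Oliveira \cite{BGNO} later established a form of the case $q=2$ in all
dimensions. Let $q_n$ be the supremum of the $q$ for which \eqref{SMT}
holds for all $\varepsilon>0$ and all nonnegative Schwartz functions $w$.
Our next two theorems show that, for large $n$,
\begin{equation}\label{qn}
\frac n2+\frac{\lfloor\sqrt n\rfloor}2\le q_n\le\frac n2+C\sqrt n\log n .
\end{equation}

\begin{theorem}\label{t:fail}
There is an absolute constant $C$ such that the following holds for all
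sufficiently large $n$. If $\frac n2+C\sqrt n\log n\le q\le\infty$, then
\eqref{SMT} fails by a power of $R$ for nonnegative $w\in C_c^\infty(B_R)$.
\end{theorem}

Fix a nonnegative Schwartz function $\gamma$ with $\gamma\ge1$ on $B_1$
and with Fourier support in $B_1$, and write $\gamma_R=\gamma(\cdot/R)$.

\begin{theorem}\label{t:hold}
Let $m\ge4$ be an integer with $m(m-1)\le n$, and let
$1\le q\le\frac{n+m}2$. Then
$$
\Big|\int_{\R^n}\gamma_R|Eg|^2w\Big|\lesssim_\varepsilon
R^\varepsilon\,\mathcal N_q(w)\|g\|_2^2
$$
for all $R\ge1$ and all Schwartz functions $w$, of any sign. In particular
\eqref{SMT} holds.
\end{theorem}

Thus \eqref{qn} identifies the leading term of $q_n$, and the second term
up to a logarithm. We do not determine $q_n$ exactly, and we do not know
whether the exponent in Theorem \ref{t:tests} must decay as $M\to\infty$.

\subsection*{Contextual remarks}
The closest earlier work is \cite{CFKOZZ}. We share with it the reduction
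to a paraboloid by rescaling, and the use of totally real fields of
bounded root discriminant to turn a constant gain into a power. The latter
idea comes from OpenAI's disproof of the unit distance conjecture; see
\cite{Alon}. Other counterexamples to \eqref{MT} and its variants appear
in \cite{CZ,Fe,BKNO}.

In \cite{Ca,CFKOZZ} line integrals are controlled on the Fourier side, by
counting frequencies in strips, and this is particular to lines. We
instead place independent random waves at the finite places of the field,
and take $Y$ to be the set where they are collectively large. Integrals
over $Y$ are then controlled by high moments, which use no geometry. The
counting step in this argument is a list-recovery bound for Chinese
remainder codes, in the spirit of \cite{GRS}. The fields are obtained by
the cutting method of Hajir, Maire and Ramakrishna \cite{HMR}.

The proof of Theorem \ref{t:hold} follows the broad--narrow scheme of
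Bourgain and Guth \cite{BG}, which was applied to weighted $L^2$ estimates
by Du and Zhang \cite{DZ}. Our narrow estimate is the argument of
\cite{CIW} carried out on slices; see also \cite{CLPY}.

\subsubsection*{Organisation}
Section 2 contains the construction common to Theorems \ref{t:tests} and
\ref{t:fail}. The three theorems are proved in Sections 3, 4 and 5.
Throughout, $\e(t)=e^{2\pi it}$.

\section{A random construction}

\subsection{Number fields}
\begin{lemma}\label{l:field}
There is an absolute constant $\rho\ge10$ with the following property. Let
$p_1,\dots,p_J>\rho^2$ be distinct primes and let $k\ge2$ be a power of
$2$. Then there is a totally real field of degree $k$ and discriminant
$\rho^k$ in which all primes above the $p_i$ are unramified and have
residue degree at most $4+2\log_2J$.
\end{lemma}

\begin{proof}
Let $\rho^2$ be a product of ten distinct primes congruent to $1$ modulo
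$4$, and let $F=\mathbb Q(\rho)$. Let $G$ be the Galois group of the
maximal pro-$2$ extension of $F$ that is unramified at all finite and
infinite places. By genus theory $G$ has generator rank $9$, and by
Shafarevich's bound it has relation rank at most $11$.

The Golod--Shafarevich--Vinberg theorem states that a pro-$2$ group with
$d$ generators and relations of Zassenhaus depths $d_i\ge2$ is infinite if
$1-dt+\sum t^{d_i}<0$ for some $t\in(0,1)$; see \cite{HMR}. Let $b$ be the
least power of $2$ with $b\ge\max(2,1+\log_4J)$. For each prime of $F$
above some $p_i$, impose on $G$ the relation $\mathrm{Frob}^b=1$, which has
depth at least $b$. Since
$$
1-\tfrac94+\tfrac{11}{16}+2J4^{-b}<0,
$$
the quotient is infinite. It therefore has an open normal subgroup of
index $k/2$. The fixed field of this subgroup is as required, its residue
degrees above the $p_i$ being at most $2b$.
\end{proof}

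Fix such a field. We identify its ring of integers $\OO$ with a lattice of
covolume $\rho^{k/2}$ in $\R^k$, with coordinatewise multiplication, so
that $\operatorname{Tr}(\alpha\beta)=\alpha\cdot\beta$. A nonzero element
$y$ of the dual lattice $\OO^\vee$ satisfies $y\OO\subset\OO^\vee$. Hence
$|y_1\cdots y_k|\ge\rho^{-k}$, and so
\begin{equation}\label{dual}
|y|\ge\sqrt k/\rho .
\end{equation}

Let $C_0$ be a large absolute constant, let $k\ge4$ and $Z\ge1$, and put
$$
P=\max p_i,\qquad H=C_0JP,\qquad T=ZH^{2k-2}.
$$
Note that $T\ge(2H)^k$ and $T\ge H^6$. Our set of times is
$$
\TT=\{\beta\in\OO:|\beta_1|\le T,\ |\beta_j|\le H^{-2}\text{ for }j\ge2\}.
$$
For distinct $\beta,\beta'\in\TT$ the norm of the difference satisfies
\begin{equation}\label{norm}
1\le|\mathrm N(\beta-\beta')|\le|\beta_1-\beta_1'|(2H^{-2})^{k-1}\le2^kZ.
\end{equation}
In particular the intervals $I_\beta=[\beta_1-H^{-2},\beta_1+H^{-2}]$ have
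disjoint doubles. Blichfeldt's principle and \eqref{norm} give
\begin{equation}\label{count}
\rho^{-k/2}Z\le\#\TT\le2^kZ+1 .
\end{equation}

\subsection{Random waves over residue rings}
Write each $p_i\OO$ as a product of pairwise coprime proper ideals $\fa$,
which we call \emph{moduli}. Divide the set of all moduli into families
$\mathcal A_1,\dots,\mathcal A_S$ of sizes $N_1,\dots,N_S$. These choices
will be made later. Let $\Gamma$ be the group of characters $y=(y_\fa)$ of
$$
\prod_i\OO/p_i\OO=\prod_\fa\OO/\fa .
$$
The character $\e(\operatorname{Tr}(\cdot)/p_i)$ factors as
$\prod_{\fa\mid p_i}\psi_\fa$. Since $p_i$ is unramified, $\psi_\fa$ is
nontrivial on each of the residue fields that make up $\OO/\fa$.

Let $\epsilon_\fa(\xi)$, for $\xi\in\OO/\fa$, be independent random
variables, uniformly distributed on the unit circle. For
$(y,\beta)\in\Gamma\times\TT$ define
$$
u_\fa(y,\beta)=(\mathrm N\fa)^{-\frac12}\sum_{\xi\in\OO/\fa}
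\epsilon_\fa(\xi)y_\fa(\xi)\psi_\fa(\beta\xi^2),\qquad D_\fa=|u_\fa|^2 .
$$
At a fixed point $D_\fa$ has mean $1$. At a point sampled according to the
density $D_\fa$ it has mean close to $2$. The following sets separate these
two behaviours:
$$
\YY_s=\Big\{(y,\beta):\sum_{\fa\in\mathcal A_s}
\min(D_\fa(y,\beta),15)\ge1.6N_s\Big\},\qquad \YY=\bigcap_{s=1}^S\YY_s .
$$

\begin{lemma}\label{l:mass}
For each $(y,\beta)$ we have
$\Ex\big[\one_{(y,\beta)\notin\YY}\prod_\fa D_\fa(y,\beta)\big]
\le1500\sum_sN_s^{-1}$.
\end{lemma}

\begin{proof}
We have $\Ex D_\fa=1$, $\Ex D_\fa^2=2-1/\mathrm N\fa$ and
$\Ex D_\fa^3\le6$. Under the probability measure with density
$\prod D_\fa$ the variables $\min(D_\fa,15)$ are independent. Since
$\min(t,15)\ge t-t^2/60$, their means are at least $1.8$, and their
variances are at most $225/4$. Now apply Chebyshev's inequality.
\end{proof}

By a \emph{test} on a set $A\times\TT$ we mean a function $\mu\ge0$,
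regarded as a measure, such that $\sum_{a\in A}\mu(a,\beta)\le1$ for each
$\beta$. The next lemma shows that a fixed test is very unlikely to
detect $\YY_s$.

\begin{lemma}\label{l:moment}
Fix $s$ and write $N=N_s$. Let $L$ and $u$ be positive integers with
$25L\le\min\sqrt{p_i}$ and $200u\le N$. Suppose that the product of any
$u$ moduli in $\mathcal A_s$ has norm greater than $2^kZ$. Then every test
$\mu$ on $\Gamma\times\TT$ of total mass at most $\Lambda$ satisfies
$$
\Ex\,\mu(\YY_s)^L\le\big(\Lambda e^{-N/20}+(200L)^u\big)^L .
$$
\end{lemma}

\begin{proof}
Consider points $z_l=(y^{(l)},\beta^{(l)})$, $1\le l\le L$. Call the index
$l$ \emph{fresh at} $\fa$ if $\beta^{(l)}$ is not congruent modulo $\fa$
to any earlier $\beta^{(l')}$. Call $l$ \emph{good} if it is fresh at all
but at most $N/100$ of the moduli in $\mathcal A_s$, and \emph{bad}
otherwise.

We first count, for fixed $z_1,\dots,z_{l-1}$, the times $\beta^{(l)}$
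that make $l$ bad. By \eqref{norm}, a time is determined by its residues
to any $u$ of the moduli. A bad time agrees with earlier times on at least
$\binom{N'}{u}$ sets of $u$ moduli, where $N'=\lceil N/100\rceil\ge2u$.
The number of bad times is therefore at most
\begin{equation}\label{bad}
L^u\binom Nu\Big/\binom{N'}u\le(200L)^u .
\end{equation}

Next we show that if exactly $h$ indices are good, then
\begin{equation}\label{ld}
\mathbf P(z_1,\dots,z_L\in\YY_s)\le e^{-hN/20}.
\end{equation}
Let $\mathcal I_\fa$ be the set of good indices that are fresh at $\fa$.
The event in \eqref{ld} implies that
$$
\sum_{\fa\in\mathcal A_s}\sum_{l\in\mathcal I_\fa}D_\fa(z_l)\ge(1.6-0.15)hN .
$$
If $\fa\mid p_i$ and $l,l'\in\mathcal I_\fa$ are distinct, then
$\beta^{(l)}-\beta^{(l')}$ is nonzero in some residue field of $\fa$. The
Gauss sum in that field gives
$|\Ex\,u_\fa(z_l)\overline{u_\fa(z_{l'})}|\le p_i^{-1/2}$. Hence the
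covariance matrix $\Sigma$ of $(u_\fa(z_l))_{l\in\mathcal I_\fa}$ has norm
at most $1.04$.

For a holomorphic polynomial $F=\sum c_\alpha z^\alpha$ we have
$\Ex|F(\epsilon)|^2=\sum|c_\alpha|^2$, while standard complex Gaussians
give $\sum\alpha!|c_\alpha|^2$. Expanding the exponential, we may
therefore bound the following expectation by its Gaussian counterpart:
$$
\Ex\exp\Big(\frac14\sum_{l\in\mathcal I_\fa}D_\fa(z_l)\Big)
\le\det(I-\Sigma/4)^{-1}\le0.74^{-h}.
$$
Since $1.45/4+\log0.74>1/20$, independence and Markov's inequality give
\eqref{ld}.

Finally expand $\mu(\YY_s)^L$. By \eqref{ld} we may attach a factor
$e^{-N/20}$ to each good index. Whether $l$ is good depends only on
$z_1,\dots,z_l$. We now sum in $z_L,z_{L-1},\dots,z_1$, in that order. By
\eqref{bad} each sum is at most $\Lambda e^{-N/20}+(200L)^u$.
\end{proof}

\subsection{Transference to the sphere}
Suppose that $J\le n-1$, and let $C_n$ be a large constant. Put
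$$
\delta=T^{-5},\qquad \ell=(H\delta)^{-2},\qquad
\Phi(x,t)=(2\pi x/\delta,-4\pi t/\delta^2)\quad(x\in\R^{n-1},\ t\in\R).
$$
Let $\mathcal Q$ be the set of half-open grid cubes of side $1/H$ in
$\R^J$ that meet $[-C_nT^3,C_nT^3]^J$. To each
$(Q,\beta)\in\mathcal Q\times\TT$ we associate the \emph{cell}
$$
Y(Q,\beta)=\Phi\big(Q\times[-C_n\sqrt T,C_n\sqrt T]^{n-1-J}\times I_\beta\big).
$$
For $\CC\subset\mathcal Q\times\TT$ let $Y(\CC)$ be the union of the
corresponding cells. When $k$ is large, the cells are disjoint boxes with
sides at least $1$, whose doubles lie in $B_{T^{12}}$. The cells with a
given $\beta$ lie in a ball of radius $O_n(\ell)$.

A \emph{labelling} is a map $\mathbf y:\mathcal Q\times\TT\to\Gamma$. It
determines the random set
$$
\CC_{\mathbf y}=\{(Q,\beta):(\mathbf y(Q,\beta),\beta)\in\YY\},
$$
and it pushes tests on $\mathcal Q\times\TT$ forward to tests on
$\Gamma\times\TT$.

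\begin{proposition}\label{p:transfer}
Suppose that $k\ge k_0(n)$ and $1500\sum N_s^{-1}\le0.1$. Let $\mathcal P$
be a property that $\CC_{\mathbf y}$ has with probability at least $0.9$,
for each fixed labelling $\mathbf y$. Then there are a set $\CC$ with
property $\mathcal P$ and a function $g\ne0$ such that
\begin{equation}\label{big}
\int_{Y(\CC)}|Eg|^2\gtrsim_n\ell\,\#\TT\,\|g\|_2^2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: an exponential sum.} Write points of $\R^{kJ}$ as
$\zeta=(\zeta^1,\dots,\zeta^J)$ with $\zeta^i\in\R^k$, and let
$\kappa(\zeta)=(\zeta^i_1/\sqrt{p_i})_{i\le J}\in\R^J$. Let
$\mathbb T=(\R^k/\OO^\vee)^J$. We identify $\Gamma$ with the subgroup
$\prod_i(p_i^{-1}\OO^\vee/\OO^\vee)$ of $\mathbb T$. By \eqref{dual}, the
lattice $\prod_ip_i^{-1}\OO^\vee$ is $r$-separated, where
$r=\sqrt k/(\rho P)$.

Fix a nonzero $\chi\in C_c^\infty(-1,1)$. Let $G$ be the multiple of
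$\prod_{i,j}\chi(\zeta^i_j/H)$ for which $\|G\|_2^2$ equals the covolume
of $\OO^J$. Choose $\eta$ uniformly in a fundamental domain of $\OO^J$ and
$z$ uniformly in $\mathbb T$, independently of each other and of
$\epsilon$. For $\xi\in\OO^J$ let
$\epsilon(\xi)=\prod_i\prod_{\fa\mid p_i}\epsilon_\fa(\xi^i)$. For
$(x,t)\in\R^J\times\R$ put
$$
U(x,t)=\sum_{\xi\in\OO^J}c_\xi\,\e(x\cdot\kappa_\xi+t|\kappa_\xi|^2),\qquad
c_\xi=\epsilon(\xi)G(\xi+\eta)\e(z\cdot\xi),\quad\kappa_\xi=\kappa(\xi+\eta).
$$
The quantity $\|c\|_2^2$ depends only on $\eta$, and has mean $1$.

Let $t\in I_\beta$. Every coordinate of $\mathbf s=te_1-\beta\in\R^k$ has
size at most $H^{-2}$, and
$$
t|\kappa(\zeta)|^2=\sum_ip_i^{-1}(\beta+\mathbf s)\cdot(\zeta^i)^2 .
$$
Consequently $|U(x,t)|=|V(\pi_\beta(x))|$, where
\begin{gather*}
V(\mathbf x)=\sum_\xi\epsilon_\beta(\xi)G_{\mathbf s}(\xi+\eta)\e(\xi\cdot\mathbf x),\qquad
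\pi_\beta(x)=z+\Big(\frac{x_ie_1}{\sqrt{p_i}}+\frac{2\beta\eta^i}{p_i}\Big)_{i\le J}\in\mathbb T,\\
\epsilon_\beta(\xi)=\epsilon(\xi)\,\e\Big(\sum_i\frac{\operatorname{Tr}(\beta(\xi^i)^2)}{p_i}\Big),\qquad
G_{\mathbf s}(\zeta)=G(\zeta)\,\e\Big(\sum_i\frac{\mathbf s\cdot(\zeta^i)^2}{p_i}\Big).
\end{gather*}
Let $\mathbf y(Q,\beta)$ be a point of $\Gamma$ nearest to the image under
$\pi_\beta$ of the centre of $Q$. This labelling depends on $(\eta,z)$ but
not on $\epsilon$.

\emph{Step 2: concentration.} We claim that
\begin{equation}\label{conc}
\Ex\big[|U(x,t)|^2\one_{(Q,\beta)\in\CC_{\mathbf y}}\big]\ge0.8
\qquad\text{for }(x,t)\in Q\times I_\beta .
\end{equation}
Define $G^\flat$ by restricting the Fourier transform of $G_{\mathbf s}$
to $B(0,r/4)$. Since
$\|\nabla G_{\mathbf s}\|_2^2\lesssim kJH^{-2}\|G\|_2^2$ with an absolute
constant, we have
$$
\|G_{\mathbf s}-G^\flat\|_2^2\le CkJ(Hr)^{-2}\|G\|_2^2\le10^{-4}\|G\|_2^2
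$$
once $C_0$ is large. Let $V^\flat$ be $V$ with $G^\flat$ in place of
$G_{\mathbf s}$. The point $\mathbf x=\pi_\beta(x)$ is uniform in
$\mathbb T$ and independent of $(\epsilon,\eta)$. As $|\epsilon_\beta|=1$,
Parseval's identity and averaging in $\eta$ give
$\Ex|V(\mathbf x)-V^\flat(\mathbf x)|^2\le10^{-4}$.

Expand $\epsilon_\beta(\xi)=\sum_{y\in\Gamma}a(y)\e(-y\cdot\xi)$, so that
$|a(y)|^2=(\#\Gamma)^{-1}\prod_\fa D_\fa(y,\beta)$. Then
$$
V^\flat(\mathbf x)=\sum_{y\in\Gamma}a(y)\Theta(\mathbf x-y),\qquad
\Theta(\mathbf x)=\sum_\xi G^\flat(\xi+\eta)\e(\xi\cdot\mathbf x).
$$
By Poisson summation $\Theta$ is supported within distance $r/4$ of
$0\in\mathbb T$, so these translates have disjoint supports. Moreover
$\Ex|\Theta(\mathbf x)|^2\ge1-10^{-4}$.

Let $\mathcal E$ be the event that $\mathbf x$ lies within $r/4$ of some
$y$ with $(y,\beta)\in\YY$. Lemma \ref{l:mass} gives
$\Ex[|V^\flat(\mathbf x)|^2\one_{\mathcal E}]\ge0.9(1-10^{-4})$. Since
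$\pi_\beta(Q)$ has diameter at most $\sqrt J/H\le r/8$, the event
$\mathcal E$ implies that $(Q,\beta)\in\CC_{\mathbf y}$. The triangle
inequality in $L^2$ now gives \eqref{conc}.

\emph{Step 3: choosing a realisation.} Write points of $\R^{n-1}$ as
$(x,x')$ with $x\in\R^J$. Let
$$
\phi(x,x')=\phi_0\big(x/T^3,x'/(b\sqrt T)\big),
$$
where $\phi_0\neq0$ is a fixed Schwartz function with Fourier support in
the unit ball and $b$ is a large constant. If $C_n$ is large, then at
least $0.9$ of the mass of $|\phi|^2$ lies in
$[-C_nT^3,C_nT^3]^J\times[-C_n\sqrt T,C_n\sqrt T]^{n-1-J}$.

Nonzero elements of $\OO$ have norm at least $1$ in absolute value. The
frequencies $\kappa_\xi$ with $c_\xi\ne0$ are therefore separated by at
least $(2H)^{1-k}P^{-1/2}\ge1/T$, and so
$\|U(\cdot,t)\phi\|_2=\|c\|_2\|\phi\|_2$ for every $t$. It follows that
$$
\mathcal F:=\frac{\int_{\Phi^{-1}Y(\CC_{\mathbf y})}|U\phi|^2}
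{2H^{-2}\,\#\TT\,\|\phi\|_2^2}\le\|c\|_2^2 .
$$
By \eqref{conc}, $\Ex\mathcal F\ge0.72=0.72\,\Ex\|c\|_2^2$. Fix $\eta$
such that $c\ne0$ and $\Ex_{\epsilon,z}\mathcal F\ge0.72\|c\|_2^2$.
Property $\mathcal P$ fails with probability at most $0.1$. Hence there is
a realisation for which $\CC=\CC_{\mathbf y}$ has property $\mathcal P$
and $\mathcal F\ge\frac12\|c\|_2^2$.

\emph{Step 4: the sphere.} On $\R^{n-1}$ put
$h(\kappa)=\sum_\xi c_\xi\widehat\phi(\kappa-(\kappa_\xi,0))$. Define $g$
on the upper hemisphere by
$$
g\big(\delta\kappa,\sqrt{1-\delta^2|\kappa|^2}\big)=\sqrt{1-\delta^2|\kappa|^2}\,h(\kappa),
$$
and let it vanish elsewhere. Then $\|g\|_2^2\le\delta^{n-1}\|h\|_2^2$,
$\|h\|_2=\|c\|_2\|\phi\|_2$, and
$$
|Eg(\Phi(x,x',t))|=\delta^{n-1}\Big|\int
\e\big((x,x')\cdot\kappa+t\omega(\kappa)\big)h(\kappa)\,d\kappa\Big|,
\qquad\omega(\kappa)=|\kappa|^2+O(\delta^2|\kappa|^4).
$$
For $|t|\le2T$, on the support of the term of $h$ indexed by $\xi$, we have
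$$
|t|\,\big|\omega(\kappa)-|\kappa_\xi|^2\big|\lesssim_nHT^{-2}+b^{-2}+T\delta^2H^4 .
$$
These supports are disjoint. By Plancherel's theorem the integral above
therefore differs from $U\phi$ by at most $0.1\|h\|_2$ in $L^2(\R^{n-1})$,
provided that $b$ and $k$ are large. Since $\Phi$ has Jacobian comparable
to $\delta^{-(n+1)}$, Step 3 gives
$$
\int_{Y(\CC)}|Eg|^2\gtrsim\delta^{2(n-1)-(n+1)}H^{-2}\,\#\TT\,\|h\|_2^2
\ge\ell\,\#\TT\,\|g\|_2^2 .\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{t:tests}}

Let $C_1$ be a large absolute constant. Take $J=1$ and
$L=\lceil(C_1M)^2\rceil$, and let $p=p_1$ be a prime in
$[(C_1M)^8,2(C_1M)^8]$. Let $k$ be the largest power of $2$ with
$p^{60k}\le R$.

If there is no such $k$, or if $k$ is bounded in terms of $n$, then
$R^{1/\log M}\lesssim_n1$. In that case a unit cube at the origin and
$g\equiv1$ prove the theorem. We may therefore assume that $k$ is large.
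Note that $R<p^{120k}$.

As moduli we take the prime ideals above $p$, placed in a single family.
By Lemma \ref{l:field} there are $N\ge k/4$ of them. Put
$$
u=\lfloor k/800\rfloor,\qquad Z=2^{-k-1}p^u .
$$
For large $C_1$ the hypotheses of Lemma \ref{l:moment} hold. Moreover
$T\le p^{5k}$, so that all cells lie in $B_R$, and by \eqref{count},
$$
(200L)^u\le p^{u/2}\le e^{-k}\,\#\TT .
$$

Let $\mu\in\mathcal M$. By linear growth,
$\nu_\mu(Q,\beta)=c_n\ell^{-1}\mu(Y(Q,\beta))$ is a test if $c_n$ is small,
and its total mass is at most $\#\TT$. For every labelling, Lemma
\ref{l:moment} gives
$$
\Ex\,\nu_\mu(\CC_{\mathbf y})^L\le(2e^{-k/80}\#\TT)^L .
$$
By Markov's inequality, the probability that
$\nu_\mu(\CC_{\mathbf y})>2e^{-k/160}\#\TT$ for some $\mu\in\mathcal M$ is
at most
$$
R^Me^{-kL/160}\le\exp\big(120Mk\log p-kL/160\big)\le0.1 .
$$
Proposition \ref{p:transfer} now provides $Y=Y(\CC)$ and $g$ satisfying
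\eqref{big} and
$$
1+\max_{\mu\in\mathcal M}\mu(Y)\lesssim_ne^{-k/160}\,\ell\,\#\TT .
$$
Since $k>\log R/(120\log p)\gtrsim\log R/\log M$, the theorem follows. \qed

\begin{proof}[Proof of Corollary \ref{c:tests}]
For Part (2), apply the theorem to the measures $c_n|Eg_j|^2dx$, using
\eqref{AH}.

For Part (1) we use standard facts about semialgebraic sets \cite{BPR},
with constants depending on $n$ and $M$. A curve $\gamma$ is a union of
$O(1)$ points and arcs that are monotone in each coordinate. It therefore
has length $O(1)$ in each unit grid cube, and meets $O(r)$ such cubes in a
ball of radius $r\ge1$. The condition that $\gamma$ meet a given cube is
semialgebraic, of bounded complexity, in the coefficients defining
$\gamma$. By the bound on the number of sign conditions, the set of cubes
meeting both $B_R$ and $\gamma$ takes only $R^{O(1)}$ values as $\gamma$
varies.

Let $\mu_\gamma$ be a small multiple of Lebesgue measure on the union of
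the triples of these cubes. These $R^{O(1)}$ measures have linear growth.
If $Y$ is as in Theorem \ref{t:tests} and $Q$ is a unit cube meeting $Y$,
then $|3Q\cap Y|\ge1$. Hence
$\mathrm{length}(\gamma\cap Y)\lesssim\mu_\gamma(Y)$, and Part (1) follows.
\end{proof}

\section{Proof of Theorem \ref{t:fail}}

We now need each line to miss almost all of the times in $\TT$. Large
moduli make the second term in Lemma \ref{l:moment} small, but there are
too few of them to control the first term. We therefore work in stages,
doubling the logarithmic size of the moduli at each stage. In this section
$n$ is large and fixed, and $k\to\infty$ through powers of $2$. Implicit
constants may depend on $n$ and $q$, while $C$ denotes an absolute constant.

\subsection{Choice of parameters}
Let $\theta=2^S$ satisfy $\sqrt n\le\theta<2\sqrt n$, and put
$$
f=4+4S,\qquad b_s=\lceil240\,\theta(1+2^{-s}f)\rceil,\qquad
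J=\sum_{s=1}^Sb_s\le C\theta\log\theta .
$$
Then $J\le n-1\le\theta^2$. Choose distinct primes
$p_1,\dots,p_J\in[\theta^{40},2\theta^{40}]$, and set $L=\theta^4$ and
$Z=e^{\theta k}$. Since $\log H\le C\log\theta$, we have $Z\le T\le Z^2$.

Assign $b_s$ of the primes $p_i$ to stage $s$. The residue degrees in
Lemma \ref{l:field} are at most $f$. We may therefore group the prime
ideals above each such $p_i$ into at least $k/(2(2^s+f))$ moduli, each of
norm at least $p_i^{2^s}$. These moduli form $\mathcal A_s$, and
$$
N_s\ge120\,\theta k2^{-s}.
$$
Let $u_s=\lceil\theta k2^{-s}/(20\log\theta)\rceil$. Any $u_s$ moduli in
$\mathcal A_s$ have a product of norm at least $Z^2>2^kZ$. For large $k$
we also have $200u_s\le N_s$ and
$$
(200L)^{u_s}\le\theta^{5u_s}\le Z^{2^{1-s}} .
$$

\begin{lemma}\label{l:stages}
Every test $\mu$ on $\Gamma\times\TT$ satisfies
$\mathbf P(\mu(\YY)>e^{4k})\le Se^{-kL}$.
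\end{lemma}

\begin{proof}
Let $\Lambda_s=e^{2k}Z^{2^{1-s}}$, so that $\Lambda_0\ge\#\TT$ and
$\Lambda_S=e^{4k}$. Since $2^s\le\theta$, we have
$\Lambda_{s-1}\le\exp(6\theta k2^{-s})\le e^{N_s/20}$.

Condition on the stages before $s$, and suppose that the restriction of
$\mu$ to $\YY_1\cap\dots\cap\YY_{s-1}$ has mass at most $\Lambda_{s-1}$.
This restriction is a test independent of $\YY_s$. By Lemma
\ref{l:moment}, the conditional $L$th moment of
$\mu(\YY_1\cap\dots\cap\YY_s)$ is at most
$(1+Z^{2^{1-s}})^L\le(e^{-k}\Lambda_s)^L$. This mass therefore exceeds
$\Lambda_s$ with conditional probability at most $e^{-kL}$. Now sum in $s$.
\end{proof}

\subsection{The weight}
For $(x_0,v)$ in the grid of spacing $T^{-2}$ in $[-T^7,T^7]^{2J}$, define
the test
$$
\nu_{x_0,v}(Q,\beta)=5^{-J}\,\big|\{t\in2I_\beta:x_0+tv\in4Q\}\big| .
$$
There are at most $T^{20J}\le\exp(40\theta^3k)$ of these. By Lemma
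\ref{l:stages} and Proposition \ref{p:transfer}, there are $\CC$ and $g$
satisfying \eqref{big} and such that $\nu_{x_0,v}(\CC)\le e^{4k}$ for all
grid points. Let $Y^*$ be the union of the doubles of the cells of
$Y(\CC)$. It lies in $B_R$, where $R=T^{12}$. We claim that
\begin{equation}\label{Ystar}
|Y^*|\lesssim\delta^{-(n+1)}T^{3J+\frac{n+1}2},\qquad
\|X\one_{Y^*}\|_\infty\lesssim e^{4k}\delta^{-2}.
\end{equation}

The first bound follows from the dimensions of the cells. For the second,
consider first a line $t\mapsto\Phi(x_0+tv,t)$ with $|v|\le1/\delta$ that
meets $Y^*$. Its arclength element is $O(\delta^{-2})\,dt$. For $|t|\le2T$,
the first $J$ coordinates of $x_0+tv$ are within $1/H$ of those of a line
from our grid. The bound then follows from the corresponding test. Every
other line makes an angle $\gtrsim1$ with the $x_n$-axis. Since $Y^*$ lies
within distance $O(T^3/\delta)$ of that axis, such a line meets it in
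length $O(T^3/\delta)\lesssim\delta^{-2}$. This proves \eqref{Ystar}.

All sides of the cells are $\gtrsim1/\delta$. Summing bump functions, we
obtain a smooth $w\ge\one_{Y(\CC)}$ with
$|\partial^\alpha w|\lesssim_\alpha\delta^{|\alpha|}\one_{Y^*}$. For each
direction $\omega$ and each integer $j\ge0$ it follows that
$$
\|\Delta_v^jXw(\omega,\cdot)\|_q\lesssim
\delta^{2j}\|X\one_{Y^*}\|_\infty^{1-\frac1q}|Y^*|^{\frac1q}.
$$
Interpolating between $j=0$ and $j=n$, and using \eqref{Ystar}, we find
$$
\mathcal N_q(w)\lesssim\delta^{-2}e^{4k}\,T^{(3J+\frac{n+1}2)/q}.
$$
On the other hand, \eqref{big} and \eqref{count} give
$\int|Eg|^2w\gtrsim\delta^{-2}\rho^{-k/2}H^{-2k}T\|g\|_2^2$. Since
$\log T\ge\theta k$, we conclude that
$$
\frac{\int_{B_R}|Eg|^2w}{\mathcal N_q(w)\|g\|_2^2}\gtrsim T^{\alpha},\qquad
\alpha=1-\frac{C\log\theta}\theta-\frac1q\Big(3J+\frac{n+1}2\Big).
$$
Recall that $\sqrt n\le\theta<2\sqrt n$ and $J\le C\theta\log\theta$. Hence
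$\alpha>0$ whenever $q\ge\frac n2+C\sqrt n\log n$ with $C$ large enough.
\qed

\section{Proof of Theorem \ref{t:hold}}

The notation of Sections 2--4 is no longer in force. We write $q_0$ for
the exponent in the statement of the theorem, and put
$$
\mathcal N=\mathcal N_{q_0}(w),\qquad q=\frac{n+m}2,\qquad r=\frac m2 .
$$
The hypotheses on $m$ give
\begin{equation}\label{numer}
2\le r\le q,\qquad\frac nq+\frac1r\ge2 .
\end{equation}

For a cap $\tau\subset\Sp$ with centre $e$ and radius $\lambda$, let
$A_\tau$ be the linear map that multiplies $e$ by $\lambda^2$ and
$\langle e\rangle^\perp$ by $\lambda$. Thus $A_\tau^{-1}B_1$ is the tube
dual to $\tau$. Let $\varphi_{\tau,a}$ be the probability density
proportional to $(1+|A_\tau x|)^{-a}$, and let
$\varphi_\tau=\varphi_{\tau,n+1}$. For $W\ge0$ define
$$
W_\tau=(W^r*\varphi_\tau)^{\frac1r},\qquad
[W]_\tau=\lambda^{-2+\frac{n+1}q}\|W_\tau\|_q .
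$$
We first control the extension operator by the quantities $[W]_\tau$, and
then control these by the X-ray transform. We shall use the local
constancy property
\begin{equation}\label{lc}
|Eg|^2\lesssim_a|Eg|^2*\varphi_{\tau,a}\qquad
\text{when }\operatorname{supp}g\subset\tau .
\end{equation}

\subsection{A weighted extension inequality}
Let $\omega_R(x)=(1+|x|/R)^{-n-1}$.

\begin{proposition}\label{p:weighted}
For each $\varepsilon>0$ there is $c>0$ such that the following holds. If
$g$ is supported in a cap $\tau$ of radius $\lambda\in[R^{-1/2},c]$, then
$$
\int|Eg|^2W\omega_R\lesssim_\varepsilon R^\varepsilon\sup_\sigma[W]_\sigma\,\|g\|_2^2,
$$
where $\sigma$ runs over the caps of radius at most $\lambda$ centred in
$2\tau$.
\end{proposition}

Let $K$ be large. Write $g=\sum g_\sigma$, where the $g_\sigma$ have
disjoint supports contained in finitely overlapping caps $\sigma$ of
radius $\lambda/K$ centred in $\tau$. Cover $\R^n$ by finitely overlapping
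translates $B$ of $A_\tau^{-1}B_{K^2}$, with centres $x_B$, and put
$$
\Omega_B(x)=(1+K^{-2}|A_\tau(x-x_B)|)^{-2n-2}.
$$
We use two known results.

\emph{The broad estimate} (\cite{Gu}; \cite[Theorem 1.9]{GHI}). After
parabolic rescaling, the $m$-broad estimate states the following. For
$\varepsilon>0$ there are $c>0$ and an integer $A$, independent of $K$,
such that for $\lambda\le c$ one can assign to each $B$ subspaces
$V_1,\dots,V_A$ of dimension $m-1$ for which
\begin{equation}\label{broad}
\Big(\sum_{B\cap B_R\ne\emptyset}\max_\sigma\|Eg_\sigma\|_{L^{2q'}(B)}^{2q'}\Big)^{\frac1{q'}}
\lesssim_{\varepsilon,K}R^\varepsilon\lambda^{-2+\frac{n+1}q}\|g\|_2^2 .
\end{equation}
Here $2q'=\frac{2(n+m)}{n+m-2}$, and the maximum is over the caps $\sigma$
at distance greater than $C\lambda/K$ from all of $V_1,\dots,V_A$.

\emph{Refined decoupling} (\cite[Theorem 4.2]{GIOW}). Consider wave
packets $F_T$ associated with $K^{-1}$-caps of a hypersurface in $\R^d$
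whose principal curvatures are comparable to $1$. Suppose that their
$L^p$ norms are comparable, where $p=\frac{2(d+1)}{d-1}$. If $Y$ is a
union of $K$-cubes in a ball of radius $K^2$, each meeting at most $M$ of
the tubes $T$, then
\begin{equation}\label{refined}
\Big\|\sum F_T\Big\|_{L^p(Y)}\lesssim_\varepsilon
K^\varepsilon M^{\frac12-\frac1p}\Big(\sum\|F_T\|_p^p\Big)^{\frac1p}.
\end{equation}
As usual, the tubes have radius $K$ and length $K^2$, enlarged by a very
small power of $K$.

\begin{lemma}\label{l:narrow}
Let $V$ be a subspace of dimension $m-1$, and let $\mathcal V$ be a set of
caps $\sigma$ within distance $C\lambda/K$ of $V$. Then
$$
\int_B\Big|\sum_{\sigma\in\mathcal V}Eg_\sigma\Big|^2W\lesssim_\varepsilon
K^\varepsilon\sum_{\sigma\in\mathcal V}\int|Eg_\sigma|^2W_\sigma\Omega_B .
$$
\end{lemma}

\begin{proof}
We may assume that $W$ is supported in $B$. Let $\varphi^V_{\sigma,a}$ be
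the probability measure on $V$ with density proportional to
$(1+|A_\sigma x|)^{-a}$. We claim that, on each translate $V'$ of $V$,
\begin{equation}\label{slice}
\int_{V'}\Big|\sum_{\sigma\in\mathcal V}Eg_\sigma\Big|^2W
\lesssim_{\varepsilon,a}K^\varepsilon\sum_{\sigma\in\mathcal V}
\int_{V'}|Eg_\sigma|^2(W^r*\varphi^V_{\sigma,a})^{\frac1r}.
\end{equation}
The Fourier support of $Eg_\sigma|_{V'}$ lies in the projection of
$\sigma$ onto $V$. These projections overlap finitely, have diameter
$O(\lambda/K)$, and lie within $O(\lambda^2/K^2)$ of the unit sphere of
$V$. After parabolic rescaling we are in the setting of \eqref{refined},
with $d=m-1$ and $1-\frac2p=\frac1r$, and with $W$ supported in a ball of
radius $O(K^2)$.

Decompose into wave packets, and discard the rapidly decaying tails. We
may also discard packets for which $\|F_T\|_p$ is less than $K^{-C'}$
times the largest such norm, or for which $\int_{3T}W^r<K^{-C'}\int W^r$.
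For $C'$ large these contributions are dominated by the right side of
\eqref{slice}, because $\varphi^V_{\sigma,a}$ decays only polynomially.

At a logarithmic cost we may now consider $N$ packets with
$\|F_T\|_p\sim\alpha$ and $\int_{3T}W^r\sim h$, and integrate over the
union $Y$ of the $K$-cubes that meet $\sim M$ of their tubes. Double
counting gives $\int_YW^r\lesssim Nh/M$. By H\"older's inequality and
\eqref{refined},
$$
\int_Y\Big|\sum F_T\Big|^2W\lesssim
K^\varepsilon M^{\frac1r}N^{\frac2p}\alpha^2(Nh/M)^{\frac1r}
=K^\varepsilon N\alpha^2h^{\frac1r}.
$$
By Bernstein's inequality, the right side is at most a constant multiple of
$$
K^{2\varepsilon}\sum_T\|F_T\|_2^2\Big(|T|^{-1}\int_{3T}W^r\Big)^{\frac1r}.
$$
This gives \eqref{slice}, since $\varepsilon$ is arbitrary.

Now integrate \eqref{slice} over the translates $V'$, and apply \eqref{lc}
and Jensen's inequality. This replaces $\varphi^V_{\sigma,a}$ by
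$\varphi^V_{\sigma,a}*\varphi_{\sigma,a}\lesssim\varphi_{\sigma,a/2}$.
Since $|A_\sigma x|\gtrsim K^{-2}|A_\tau x|$, for large $a$ we have
$$
\varphi_{\sigma,a/2}(x-y)\lesssim\varphi_\sigma(x-y)\Omega_B(x)^r
\qquad\text{for }y\in B .
$$
The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:weighted}]
The tube dual to $\tau$ has length at most $R$. Hence \eqref{lc} and
Jensen's inequality give
\begin{equation}\label{smooth}
\int|Eg|^2W\omega_R\lesssim\int|Eg|^2W_\tau\omega_R .
\end{equation}
The function $W_\tau$ is essentially constant on translates of that tube,
so $\|W_\tau\|_\infty\lesssim\lambda^2[W]_\tau$. If
$\lambda\le KR^{-1/2}$, then \eqref{AH} bounds \eqref{smooth} by
$O(K^2[W]_\tau\|g\|_2^2)$.

Suppose instead that $\lambda>KR^{-1/2}$, so that $\omega_R$ is
essentially constant on each $B$. On $B$ we split the caps $\sigma$ into
those far from all the subspaces $V_1,\dots,V_A$, and $A$ families each
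close to one of them. For the far caps we use the triangle inequality,
H\"older's inequality and \eqref{broad}, on each ball of a covering by
translates of $B_R$. For the other families we use Lemma \ref{l:narrow}
together with $\sum_B\omega_R(x_B)\Omega_B\lesssim\omega_R$. This gives
$$
\int|Eg|^2W\omega_R\le C_{\varepsilon,K}R^\varepsilon[W]_\tau\|g\|_2^2
+C_\varepsilon K^\varepsilon\sum_\sigma\int|Eg_\sigma|^2(W_\tau)_\sigma\,\omega_R .
$$

The function $(W_\tau)_\sigma^r$ is the convolution of $W^r$ with a
probability density. By Young's inequality in $L^{q/r}$ we therefore have
$[(W_\tau)_\sigma]_{\sigma'}\le[W]_{\sigma'}$ for every cap $\sigma'$.
Choose $K$ so that $C_\varepsilon\le K^\varepsilon$, and iterate at most
$\log R/\log K$ times. Since $\sum\|g_\sigma\|_2^2=\|g\|_2^2$, the
proposition follows with $3\varepsilon$ in place of $\varepsilon$.
\end{proof}

\subsection{Inverting the X-ray transform on planes}

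\begin{lemma}\label{l:invert}
Let $\lambda\le8$, $\lambda^2\lesssim a\lesssim\lambda$ and $e\in\Sp$. Let
$F=b(D)w$, where $b$ is supported in
$\{|\xi|\sim\lambda,\ |\xi\cdot e|\lesssim a\}$ and is a smooth bump at
scale $a$ in the direction $e$ and at scale $\lambda$ in the orthogonal
directions. Then
\begin{enumerate}
\item $\|F\|_\infty\lesssim a\,\mathcal N$;
\item if $a\sim\lambda^2$, then $[|F|]_\sigma\lesssim\mathcal N$ for every
cap $\sigma$ with centre $e$ and radius $1/\rho\le\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a partition of unity, we may assume that there is a two-dimensional
subspace $\Pi\ni e$ such that the projection of each
$\xi\in\operatorname{supp}b$ onto $\Pi$ has length $\sim\lambda$. For a
unit vector $\omega\in\Pi$, let $\omega'\in\Pi$ be a unit vector
orthogonal to it, and let $\pi_\omega$ be the projection onto
$\langle\omega\rangle^\perp$. The Fourier slice theorem and polar
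coordinates in $\Pi$ give
$$
F(x)=C\int_Ih_\omega(\pi_\omega x)\,d\omega,\qquad
h_\omega=|\omega'\cdot D_v|XF(\omega,\cdot).
$$
Here $I$ may be taken to be an arc of length $\sim a/\lambda$ about $e$,
since $b$ vanishes on $\langle\omega\rangle^\perp$ unless
$|\omega'\cdot e|\lesssim a/\lambda$. For $\omega\in I$ the restriction of
$b$ to $\langle\omega\rangle^\perp$ is a bump at scale $\lambda$,
supported where $|\xi|\sim\lambda$. By Young's inequality,
\begin{equation}\label{hbound}
\|h_\omega\|_s\lesssim\lambda^{1-\frac{n-1}s}\mathcal N\qquad
\text{for }q_0\le s\le\infty .
\end{equation}
Taking $s=\infty$ proves Part (1).

For Part (2), write $F=C\mathcal Bh$, where
$$
\mathcal Bh(x)=\int_I(Ph_\omega)(\pi_\omega x)\,d\omega
$$
and $P$ is a smooth frequency cutoff to $|\xi\cdot\omega'|\sim\lambda$. We
estimate $\mathcal B$ on general functions $h$, whose norms are taken with
respect to normalised measure on $I$ and Lebesgue measure in $v$. We have
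\begin{equation}\label{two}
\|\mathcal Bh\|_\infty\lesssim\lambda\|h\|_\infty,\qquad
\|\mathcal Bh\|_2\lesssim\|h\|_2 .
\end{equation}
The second bound follows from Plancherel's theorem, and holds separately
on each plane parallel to $\Pi$.

In such a plane consider a $\rho\times\rho^2$ rectangle with long
direction $e$. For $\omega\in I$, its projection along $\omega$ lies in an
interval of length $\sim\lambda\rho^2$. By the planar $L^2$ bound, the
parts of the $h_\omega$ in the doubles of these intervals contribute
$O(\lambda\rho^2\|h\|_\infty^2)$ to the integral of $|\mathcal Bh|^2$ over
the rectangle. The kernel of $P$ decays rapidly at scale $1/\lambda$, so
the remaining parts contribute $O(\lambda(\lambda\rho)^{-1}\|h\|_\infty)$
to $\mathcal Bh$ pointwise there. Averaging over such rectangles, we obtain
\begin{equation}\label{three}
\big\|(|\mathcal Bh|^2*\varphi_\sigma)^{\frac12}\big\|_\infty
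\lesssim\lambda(\lambda\rho)^{-\frac12}\|h\|_\infty .
\end{equation}

The three estimates \eqref{two} and \eqref{three} bound the linear map
$h\mapsto\mathcal Bh(x-y)$ into $L^s(dx;L^t(\varphi_\sigma\,dy))$ for
$(s,t)=(\infty,\infty)$, $(2,2)$ and $(\infty,2)$. We interpolate them with
weights $1-\frac2r$, $\frac2q$ and $\frac2r-\frac2q$ to get
$$
\big\|(|\mathcal Bh|^r*\varphi_\sigma)^{\frac1r}\big\|_q\lesssim
\lambda^{1-\frac2q}(\lambda\rho)^{\frac1q-\frac1r}\|h\|_q .
$$
Together with \eqref{hbound}, this gives
$$
[|F|]_\sigma\lesssim(\lambda\rho)^{2-\frac nq-\frac1r}\mathcal N .
$$
Since $\lambda\rho\ge1$, Part (2) follows from \eqref{numer}.
\end{proof}

\subsection{Conclusion of the proof}
Let $c$ be as in Proposition \ref{p:weighted}. Write $w=\sum w_\lambda$,
where $\lambda$ is dyadic and $w_\lambda$ has Fourier support in
$\lambda/2\le|\xi|\le2\lambda$. The function $\gamma_R|Eg|^2$ has Fourier
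support in $B_3$, so only $\lambda\le8$ contributes. By \eqref{AH} and
Part (1) of Lemma \ref{l:invert} with $a=\lambda$, each $w_\lambda$
contributes $O(R\lambda\,\mathcal N\|g\|_2^2)$. This disposes of the terms
with $\lambda\le1/R$, and allows us to assume that $R\ge c^{-2}$.

Fix $\lambda\in(1/R,8]$. Write $g=\sum g_\tau$, where the $g_\tau$ have
disjoint supports contained in finitely overlapping caps $\tau$ of radius
$\min(\lambda,c)$, with centres $e_\tau$. The integral
$$
\int\gamma_R\,Eg_\tau\overline{Eg_{\tau'}}\,w_\lambda
$$
vanishes unless $\operatorname{dist}(\tau,\tau')\lesssim\lambda$, and each
$\tau$ has $O_\varepsilon(1)$ such neighbours $\tau'$. For these pairs,
$\gamma_REg_\tau\overline{Eg_{\tau'}}$ has Fourier support where
$|\xi\cdot e_\tau|\lesssim a:=\lambda^2+1/R$. We may therefore replace
$w_\lambda$ by a function $F_\tau$ of the type considered in Lemma
\ref{l:invert}, and bound the integral by a constant multiple of
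$$
\int\big(|Eg_\tau|^2+|Eg_{\tau'}|^2\big)|F_\tau|\,\omega_R .
$$

If $\lambda\le R^{-1/2}$, then $a\sim1/R$. By Part (1) of Lemma
\ref{l:invert} and \eqref{AH}, this expression is
$O(\mathcal N(\|g_\tau\|_2^2+\|g_{\tau'}\|_2^2))$.

If $\lambda>R^{-1/2}$, then $a\sim\lambda^2$, and $F_\tau$ satisfies the
hypotheses of Lemma \ref{l:invert} for every $e$ within $O(\lambda)$ of
$e_\tau$. Proposition \ref{p:weighted} and Part (2) of that lemma then
give the same bound with an additional factor $R^\varepsilon$.

Summing in $\tau$ and $\tau'$, and over the $O(\log R)$ values of
$\lambda$, completes the proof. \qed

\end{document}
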